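\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,cite,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}{\sc Lemma}[section]
\newtheorem{proposition}{\sc Proposition}[section]
\newtheorem{remark}{\sc Remark}
\newtheorem{definition}{\sc Definition}[section]
\def\p{\partial}
\def\R{\mathbb{R}}
\def\cS{\mathcal{S}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks[4]

\title[Splash singularity for the Stefan problem]
{On the Splash Singularity for the two-phase Stefan problem with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Finite-time splash singularities are constructed for the two-phase Stefan problem with the Gibbs--Thomson law, with or without kinetic undercooling, in every dimension $d\ge2$. The interface touches itself at one point with non-zero speed, while all derivatives of the interface and of the temperature in each phase stay bounded. No symmetry is assumed, and the singularity persists under small perturbations of the data. We also determine the $C^2$ closure of the set of terminal shapes. Without undercooling, the only constraint is that the mean curvatures of the colliding sheets agree at a contact point. The proof carries the method of estimates uniform in the initial gap, used for one-phase viscous flows by Coutand--Shkoller and Hong--Luo--Zhao, over to a problem in which the gap is filled by a second phase.
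\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^d$, $d\ge2$, be a bounded smooth domain. We study the two-phase Stefan problem with surface tension:
\begin{subequations}\label{stefan}
\begin{alignat}{2}
u_t&=\Delta u \qquad&&\text{in }\ \Omega\setminus\Gamma(t),\label{heat}\\
u^+=u^-&=H+\beta V\qquad &&\text{on }\ \Gamma(t),\label{GT}\\
V&=[\p_n u] &&\text{on }\ \Gamma(t),\label{jump}\\
\p_\nu u&=0 &&\text{on }\ \p\Omega,\\
(\Gamma,u)&=(\Gamma_0,u_0) &&\text{at }\ t=0.
\end{alignat}
\end{subequations}
The \emph{interface} $\Gamma(t)\subset\Omega$ is a closed embedded hypersurface which separates two open phases $\Omega^\pm(t)$. Either phase may be the one adjacent to $\p\Omega$, whose outer normal is $\nu$. The unit normal $n$ of $\Gamma(t)$ points into $\Omega^+(t)$, $H=\dv_\Gamma n$ is the mean curvature, and $V$ is the normal velocity. We write $u^\pm=u|_{\Omega^\pm}$ and $[\p_nu]=\p_nu^+-\p_nu^-$. The function $u$ is the temperature when $\Omega^-$ is the liquid. Exchanging the phases and replacing $u$ by $-u$ leaves the system unchanged. The constant $\beta\ge0$ measures kinetic undercooling. Our main interest is in $\beta=0$, where \eqref{GT} is the Gibbs--Thomson law. The thermal coefficients of both phases are taken equal to one.

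We ask whether a smooth solution of \eqref{stefan} can run into a change of topology, a merging of two parts of one phase or a pinching of the other, without first losing regularity. For fluids this event is called a splash. It was discovered for water waves by Castro, C\'ordoba, Fefferman, Gancedo and G\'omez-Serrano \cite{CCFGG13}, and for the three-dimensional Euler equations by Coutand and Shkoller \cite{CS14}. Those proofs solve the equations backward in time. For viscous fluids this is impossible, and other methods were found in \cite{CCFGG19,CS19}. The method of Coutand and Shkoller \cite{CS19} starts from data in which two sheets of the boundary lie at distance $\epsilon$ and approach each other at a speed of order one. One then proves estimates on a time interval independent of $\epsilon$. Hong, Luo and Zhao \cite{HLZ} extended it to magnetohydrodynamics, where a second bulk field has to be constructed and estimated uniformly in $\epsilon$. Their paper is the starting point of ours. Viscous flow with surface tension was treated recently by Giga and Gu \cite{GG}.

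In all these works the gap between the sheets is empty. When it contains a second fluid, the principal results are negative: smooth splashes are excluded for planar vortex sheets \cite{FIL,CS16}, and for Muskat interfaces and quasi-geostrophic fronts \cite{GS}.

For the Stefan problem with surface tension, local classical solutions were obtained by Chen and Reitich \cite{CR} for $\beta>0$, and by Radkevich \cite{Ra} and Escher, Pr\"uss and Simonett \cite{EPS} for $\beta=0$. Stability of equilibria is studied in \cite{HG,Ha,PSZ}. Global weak solutions, which allow changes of topology, are due to Luckhaus \cite{Lu} and Almgren and Wang \cite{AW}. The rigorous studies of breakdown that we know of concern radial solutions \cite{Me,HHV}. The criterion for global existence of Pr\"uss, Simonett and Zacher \cite{PSZ}, proved for a thermodynamically consistent variant, assumes a uniform ball condition. Self-contact is thereby excluded by hypothesis.

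Loss of embeddedness is known for local flows such as surface diffusion \cite{GI,MS}. The closest result to ours is that of Lippoth \cite{Li}, who proved it for the \emph{one-phase, quasistationary, planar} Stefan problem \emph{with} kinetic undercooling. These arguments extend the flow to overlapping configurations. For \eqref{stefan} such an extension is not available, because the heat equation has to be solved in the disappearing gap. To our knowledge, no splash was known for the two-phase problem, for any $d\ge2$ or $\beta\ge0$.

To state the results, let $M$ be a closed $(d-1)$-manifold, not necessarily connected.

\begin{definition}\label{def-contact}
A \emph{contact surface} is a smooth non-injective immersion $X:M\to\Omega$ with a unit normal $N$ such that, for some small $s_0>0$, the map $(\alpha,s)\mapsto X(\alpha)-sN(\alpha)$ is injective on $M\times(0,s_0)$, and for each such $s$ it parametrizes an interface with normal $N$. Two distinct points of $M$ with the same image under $X$ form a \emph{contact pair}.
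\end{definition}

At a contact pair $\alpha_\pm$ the two collars are disjoint, so the normals are opposite. After a rigid motion the contact point is the origin, and the two sheets are graphs
\begin{equation}\label{sheets}
x_d=h_+(x'),\qquad x_d=-h_-(x'),\qquad x'\in\R^{d-1},
\end{equation}
with $h_\pm(0)=0$ and $\nabla h_\pm(0)=0$. The phase $\Omega^+$ lies between them. The \emph{gap} and the mean curvatures of the sheets are
\[
g=h_++h_-\ge0,\qquad H_\pm=\cM(h_\pm),\qquad \cM(h):=\dv\frac{\nabla h}{\sqrt{1+|\nabla h|^2}}.
\]
A contact surface is \emph{simple} if it has only one contact pair and $\nabla^2g(0)>0$. A simple contact surface is \emph{balanced} if
\begin{equation}\label{balanced}
H_+-H_-=\kappa g\quad\text{near $x'=0$, for some smooth function $\kappa$}.
\end{equation}

\begin{definition}\label{def-splash}
A smooth solution of \eqref{stefan} on $[0,T)$ forms a \emph{splash} at time $T$ if all derivatives of $u^\pm$ are bounded for $t<T$, and $\Gamma(t)$ has a parametrization $X\in C^\infty(M\times[0,T])$ whose \emph{terminal surface} $X(\cdot,T)$ is a contact surface. The splash is \emph{simple} if this surface is simple and $V(\alpha_+,T)+V(\alpha_-,T)>0$.
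\end{definition}

The last condition says that the gap closes with non-zero speed. Initial data are called \emph{compatible} if they are smooth in each phase and satisfy the compatibility conditions of all orders; see Section \ref{sec-hist}.

\begin{theorem}[Finite-time splash singularity]\label{main}
Let $d\ge2$ and $\beta\ge0$. Let $X_*$ be a simple contact surface, balanced if $\beta=0$. For every small $\epsilon>0$ there are compatible data $(\Gamma^\epsilon_0,u^\epsilon_0)$ with the following properties.
\begin{enumerate}
\item Problem \eqref{stefan} has a smooth solution which forms a simple splash at a time $T^\epsilon=\epsilon+O(\epsilon^2)$.
\item The terminal surfaces converge to $X_*$ in $C^\infty$ as $\epsilon\to0$.
\item For each such $\epsilon$, all compatible data in some $C^\infty$ neighborhood of $(\Gamma^\epsilon_0,u^\epsilon_0)$ also give a smooth solution which forms a simple splash.
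\end{enumerate}
Conversely, if $\beta=0$, the terminal surface of every simple splash is balanced.
\end{theorem}

\begin{theorem}[The terminal shapes]\label{shapes}
Let $d\ge2$ and let $X$ be any contact surface.
\begin{enumerate}
\item If $\beta>0$, then $X$ is a $C^\infty$ limit of terminal surfaces of splashes.
\item If $\beta=0$, then $X$ is a $C^2$ limit of terminal surfaces of splashes if and only if it has a contact pair $\alpha_\pm$ with $H(\alpha_+)=H(\alpha_-)$.
\end{enumerate}
\end{theorem}

Limits are taken among immersions of $M$ with their normals. A simple contact surface whose two sheets are mirror images is balanced. Hence Theorem \ref{main} applies to a horseshoe whose tips touch, and to a biconcave disc (a dumbbell if $d=2$) whose faces touch. Both merging and pinching therefore occur for interfaces diffeomorphic to a sphere, and bounds on the curvature and all its derivatives do not imply the uniform ball condition. For $\beta=0$, two externally tangent balls are a limit of terminal surfaces exactly when their radii are equal.

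The scheme of the proof is that of \cite{CS19,HLZ}: data with gap of order $\epsilon$, a common time interval for the estimates, and a closing speed of order one. In those papers the constants are uniform because each chart of the fluid domain contains only one sheet. Here the phase $\Omega^+$ degenerates, and the Stefan condition contains a flux of size $(H_+-H_-)/g$ when $\beta=0$. We avoid estimating this flux by writing $u$ as a heat potential with density $V$. The potential of each sheet is regular on both sides of that sheet, wherever the other sheet lies. The price is that the energy degenerates, since opposite densities on nearby sheets almost cancel. Lemma \ref{lem-coer} restores the missing control from the dissipation due to surface tension, using that the contact set is at most one point. The data are time slices of a single approximate solution which remains smooth up to contact.

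Section \ref{sec-pre} collects notation and the results that we quote. The initial data are built in Section \ref{sec-data}. Section \ref{sec-est} reduces the problem to an equation on $M$ and proves the estimates that are uniform in the gap. Both theorems are proved in Section \ref{sec-proof}.

\section{Preliminaries}\label{sec-pre}

Until the last subsection of the paper, a simple contact surface $X_*$ is fixed. It has normal $N$, contact pair $\alpha_\pm$, sheets $h_\pm^*$ and gap $g^*$. Constants may always depend on $X_*$, $\Omega$ and an upper bound for $\beta$.

\subsection{Some notations}
We give $M$ the metric and the measure $d\alpha$ induced by $X_*$, and put $M_t=M\times(-1,t)$. The symbol $\p$ stands for $\p_t$ or for a member of a fixed finite family of vector fields spanning $TM$. The symbol $\nabla$ involves space derivatives only. The norms of $C^k(M_t)$ and $H^k(M_t)$ count space and time derivatives equally. For $0<\gamma<1$, $C^{j+\gamma}$ denotes the parabolic H\"older class, in which $\p_t$ counts twice. We write
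\[
f_k=\p_t^kf,\qquad \cL=\p_t-\Delta .
\]
A function is \emph{flat} on a set if all its derivatives vanish there. Borel's lemma, that every formal Taylor series at a point or along a hypersurface is realized by a smooth function, is used repeatedly.

\subsection{Interfaces near $X_*$}\label{sec-geo}
Let $J(\alpha,s)$ be the Jacobian of $(\alpha,s)\mapsto X_*(\alpha)+sN(\alpha)$. For small $z$ define $\varrho(\alpha,z)$ by $\int_0^{\varrho}J(\alpha,s)\,ds=z$. To a small function $f$ on $M$ we associate the immersion
\[
X=X_f=X_*+\varrho(\alpha,f)N .
\]
Its area element is $dS=a(\alpha,f,\nabla f)\,d\alpha$ with a smooth function $a(\alpha,z,p)$, and its normal is a smooth function of $(\alpha,f,\nabla f)$. If $f$ depends on time, the choice of $\varrho$ gives $V\,dS=f_t\,d\alpha$. By the first variation of area,
\begin{equation}\label{HV}
V=f_t/a,\qquad H=-\dv a_p+a_z .
\end{equation}

Choose $r_0>0$ small, and then $\theta>0$ small. There is $c_0>0$ such that the following holds whenever $\|f\|_{C^2(M)}\le\theta$.
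\begin{enumerate}
\item We have $a\ge\frac12$ and $a_{pp}\ge\frac12$, and $X_f(M)$ lies in a fixed open set $\Omega'\Subset\Omega$.
\item In $\{|x'|<r_0,\ |x_d|<r_0\}$ the surface consists of two graphs \eqref{sheets}. Their gap satisfies $\nabla^2g\ge c_0$, is positive for $|x'|\ge r_0/4$, and has its minimum in $|x'|<r_0/4$.
\item All double points of $X_f$ come from zeros of $g$.
\end{enumerate}
We call $f$ \emph{admissible} if $\|f\|_{C^2(M)}\le\theta$ and $g>0$. Then $X_f(M)$ is an interface. No lower bound on $\min g$ is imposed. A time-dependent $f$ is admissible if it is so at each time.

\subsection{Heat potentials}
Let $\Phi(x,\tau)=(4\pi\tau)^{-d/2}e^{-|x|^2/4\tau}$ and let $f$ be admissible for $-1\le t<T$. A \emph{density} is a function $\sigma(\alpha,t)$ which vanishes for $t\le-\frac12$. Its potential is
\[
\cS\sigma(x,t)=\int_{-1}^t\int_M\Phi(x-X(\alpha,s),t-s)\,\sigma(\alpha,s)\,d\alpha\,ds .
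\]
For smooth $f$ and $\sigma$, the function $U=\cS\sigma$ is continuous and satisfies
\begin{equation}\label{pot}
\cL U=X_\#\sigma\ \text{ in }\R^d,\qquad [\p_nU]=-\sigma/a ,
\end{equation}
where $X_\#\sigma$ is the push-forward of $\sigma\,d\alpha$ by $X(\cdot,t)$. We quote two results. The first is the Schauder theory for the transmission problem \eqref{pot}.

\begin{lemma}[\mbox{cf. \cite[Chs. IV and VII]{LSU}}]\label{lem-sch}
Let $j\ge2$. Suppose that, on a compact time interval, the interface is embedded and of class $C^{j+\gamma}$, and that $\sigma\in C^{j-1+\gamma}$. Then $\cS\sigma$ is of class $C^{j+\gamma}$ up to the interface from each side. Its norm is bounded in terms of these two norms and the width of a tubular neighborhood. After pulling back to a fixed domain, it depends continuously on $f$ and $\sigma$. The same holds for a compactly supported density on a single graph.
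\end{lemma}

\begin{lemma}[\mbox{cf. \cite{LM,HL}}]\label{lem-max}
Let $\psi$ be bounded and Lipschitz on $\R^{d-1}\times\R$, let $1<p<\infty$, and set
\[
U(x,t)=\int_{-\infty}^t\int_{\R^{d-1}}\Phi\big(x-(y',\psi(y',s)),t-s\big)\,\sigma(y',s)\,dy'ds .
\]
Then, with $C$ depending only on $d$, $p$ and $\|\psi\|_{W^{1,\infty}}$,
\[
\Big\|\sup_{r\ne0}|\nabla U(x',\psi(x',t)+r,t)|\Big\|_{L^p(dx'dt)}\le C\|\sigma\|_{L^p}.
\]
\end{lemma}

The cited papers bound the larger non-tangential maximal function. They only need $\psi$ to be Lipschitz in $x'$ with half a time derivative in parabolic BMO.

\subsection{Compatible data and their histories}\label{sec-hist}
Let $\Gamma_0$ be smooth, and let $u_0$ be smooth up to the boundary in each phase. These data are \emph{compatible} if they are the initial values of a smooth family of interfaces and a piecewise smooth function $u^\sharp$ which satisfy \eqref{stefan} up to errors flat at $t=0$. Two data are close in $C^\infty$ if a diffeomorphism close to the identity maps one interface to the other and makes the temperatures close in each phase.

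Suppose that $\Gamma_0$ is given by an admissible function, and let $f^\sharp$ describe the family above. The Taylor coefficients of $f^\sharp$ at $t=0$ are computed recursively from \eqref{heat} and \eqref{jump}. Thus they are determined by the data and depend continuously on them.

A \emph{history} of the data is an admissible $f\in C^\infty(M\times[-1,0])$ which is independent of $t$ for $t\le-\frac12$ and has the same Taylor series at $t=0$ as $f^\sharp$. It is not required to solve any equation. Given a history, put
\begin{equation}\label{w0}
w_0=u_0+\cS f_1(\cdot,0),\qquad \Lambda_j=\|f\|_{C^j(M_0)}+\|w_0\|_{C^j(\overline\Omega)} .
\end{equation}

\begin{lemma}\label{lem-w0}
The function $w_0$ is smooth across $\Gamma_0$.
\end{lemma}

\begin{proof}
Continue $f$ by $f^\sharp$ for $t>0$. By \eqref{pot}, the function $u^\sharp+\cS f_1$ solves the heat equation on each side, and has no jump in its value or normal derivative, all up to errors flat at $t=0$. The heat equation expresses the higher normal derivatives through tangential and time derivatives of these Cauchy data. Hence no normal derivative jumps at $t=0$.
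\end{proof}

\section{Construction of the initial data}\label{sec-data}

In this section $X_*$ is assumed to be balanced if $\beta=0$. We build an approximate solution on $[-1,0)$ which reaches $X_*$ at $t=0$. The data will be its value at $t=-\epsilon$.

\subsection{The sequence of initial interfaces}
For moving sheets $h_\pm(x',t)$, the boundary values required by \eqref{GT} are
\[
b_\pm=\cM(h_\pm)-\beta\,\frac{\p_th_\pm}{\sqrt{1+|\nabla h_\pm|^2}} .
\]

\begin{lemma}\label{lem-motion}
Near $(x',t)=(0,0)$ there are smooth $h_\pm$ with $h_\pm(\cdot,0)=h_\pm^*$, and a smooth $\kappa(x')$, such that $\lambda:=-g_t(0,0)>0$ and $b_+-b_--\kappa g$ is flat at $(0,0)$.
\end{lemma}

\begin{proof}
Let $\beta>0$. Take $\kappa=0$ and $h_-=h_-^*-\mu t$. The equation $b_+=b_-$ can be solved for $\p_th_+$. It therefore determines a Taylor series in $t$ for $h_+$, which we realize by Borel's lemma. Then $\lambda=2\mu+(H_--H_+)(0,0)/\beta$, which is positive for large $\mu$.

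Let $\beta=0$. Take $\kappa$ from \eqref{balanced}, put $h_-=h_-^*-t$, and seek a series $h_+\sim h_+^*+\sum_{j\ge1}t^jh_j(x')$. The equation
\[
\cM(h_+)-\cM(h_-)-\kappa(h_++h_-)=0
\]
holds at order $t^0$ by \eqref{balanced}. At order $t^j$ it prescribes $(\cM'(h_+^*)-\kappa)h_j$ in terms of the previous coefficients. This operator is elliptic, so the equation has a formal power series solution at $x'=0$ with zero Cauchy data on $\{x_1=0\}$. Apply Borel's lemma in $x'$ for each $j$, and then in $t$. Since $h_1(0)=0$, we get $\lambda=1$.
\end{proof}

Since $\nabla^2g^*(0)>0$ and $\lambda>0$, for small $|x'|$ and small $t\le0$ we have
\begin{equation}\label{gap}
C^{-1}(|x'|^2+|t|)\le g(x',t)\le C(|x'|^2+|t|).
\end{equation}
Cut off $h_\pm-h_\pm^*$ in $x'$, within the region where $g_t<0$, and keep the rest of $X_*$ fixed. For small $t<0$ the resulting surfaces are embedded. Now replace $t$ by a smooth function of $t$ which equals $t$ near $0$, is small and negative for $t<0$, and is constant for $t\le-\frac12$. We obtain a smooth function $f^{\rm ap}$ on $M\times(-\infty,0]$, admissible for $t<0$ and stationary for $t\le-\frac12$, with
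\[
f^{\rm ap}(\cdot,0)=0,\qquad \|f^{\rm ap}(\cdot,t)\|_{C^2(M)}\le\theta/4 .
\]

\subsection{The initial temperature}

\begin{lemma}\label{lem-temp}
For the motion $f^{\rm ap}$ there is a function $u^{\rm ap}$ on $\R^d\times[-1,0)$, supported in a fixed compact subset of $\Omega$, such that
\begin{enumerate}
\item all its derivatives are bounded in each phase;
\item it satisfies \eqref{GT} and \eqref{jump};
\item the residual $R=\cL u^{\rm ap}$, computed in each phase, is flat on the interface.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: a formal solution at the contact point.} Set
\[
F=b_-+\kappa\,(x_d+h_-),\qquad P=(x_d-h_+)(x_d+h_-).
\]
For every smooth $q$, the function $v=F+Pq$ equals $b_-$ on the lower sheet. By Lemma \ref{lem-motion}, it equals $b_+$ on the upper sheet up to an error flat at the origin. We choose $q$ so that $\cL v$ is flat at $(x,t)=(0,0)$.

Give $x'$ the weight $1$, and give $x_d$ and $t$ the weight $2$. The Taylor series of $h_\pm$ contain only weights at least $2$. So the series of $P$ begins with a polynomial $P_4$ of weight $4$, which is a monic quadratic in $x_d$. If $q$ is homogeneous of weight $j$, then
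\[
\cL(Pq)=-\p_{x_d}^2(P_4q)+\text{terms of weight greater than }j .
\]
The map $q\mapsto\p_{x_d}^2(P_4q)$ sends the finite-dimensional space of polynomials of weight $j$ to itself. It is injective, because $P_4q$ has degree at least two in $x_d$ when $q\ne0$. Hence it is bijective. We solve for the series of $q$ weight by weight and apply Borel's lemma.

\emph{Step 2: formal solutions along the interface.} Choose a smooth function $\zeta$ on $M\times[-1,0]$ which equals $\p_nv$ near $(\alpha_\pm,0)$. In the collar coordinates $x=X(\alpha,t)+sn(\alpha,t)$, the operator $\cL$ is $-\p_s^2$ plus terms with at most one $\p_s$. By recursion and Borel's lemma there are smooth functions $y^\pm(\alpha,s,t)$, $-1\le t\le0$, such that at $s=0$
\[
y^\pm=H+\beta V,\qquad \p_sy^+=\zeta,\qquad\p_sy^-=\zeta-V,\qquad \cL y^\pm\text{ is flat}.
\]
Near the origin, $y^+$ defines two smooth functions of $(x,t)$, one from each sheet. Call them $y_{\rm up}$ and $y_{\rm low}$. Each solves the same formal non-characteristic Cauchy problem at the origin as $v$. Therefore $y_{\rm up}-y_{\rm low}$ is flat at $(0,0)$.

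\emph{Step 3: gluing.} Let $\omega$ be smooth on $[0,1]$, equal to $0$ near $0$ and to $1$ near $1$. In the part of the gap near $(0,0)$ use the function
\[
y_{\rm low}+\omega\Big(\frac{x_d+h_-}{g}\Big)(y_{\rm up}-y_{\rm low}).
\]
In the gap $|x|+|t|\le Cg^{1/2}$ by \eqref{gap}, so every derivative of $y_{\rm up}-y_{\rm low}$ is $O(g^j)$ for all $j$. Each derivative of the cut-off is bounded by a negative power of $g$. Thus this function has bounded derivatives of all orders. Above and below the gap use $y^-$.

Near every other point of the space-time interface, including those with $t=0$, use $y^\pm$ in $\Omega^\pm$. Away from the interface use $0$. Patch these functions by a finite partition of unity on $\overline\Omega\times[-1,0]$. For each $t<0$ the result equals $y^\pm$ near the interface, so it has properties (1)--(3).
\end{proof}

We define $(\Gamma_0^\epsilon,u_0^\epsilon)$ to be the interface and the temperature of this approximate solution at time $-\epsilon$.

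\begin{proposition}\label{prop-data}
The data $(\Gamma_0^\epsilon,u_0^\epsilon)$ are compatible, and $f(\cdot,t)=f^{\rm ap}(\cdot,t-\epsilon)$ is a history for them. There are constants $\Lambda^*_j$ and $C_0$, independent of $\epsilon$, such that $\Lambda_j\le\Lambda_j^*$ for all $j$, and the gap of this history satisfies
\begin{equation}\label{closing}
|g(0,0)-\lambda\epsilon|<C_0\epsilon^2,\qquad|\nabla g(0,0)|+|g_t(0,0)+\lambda|<C_0\epsilon .
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{lem-temp}, $R$ is smooth on $\R^d\times[-1,0)$ with bounded derivatives of all orders. By \eqref{jump} and \eqref{pot}, the function $w^{\rm ap}=u^{\rm ap}+\cS f_1^{\rm ap}$ solves $\cL w^{\rm ap}=R$ in all of $\R^d$. For $t\le-\frac12$ we have $V=0$, so $y^+$ and $y^-$ have the same Taylor series on the interface. Hence $w^{\rm ap}(\cdot,-1)\in C_c^\infty(\R^d)$. Duhamel's formula now bounds all derivatives of $w^{\rm ap}$ on $\R^d\times[-1,0)$. Since $w_0=w^{\rm ap}(\cdot,-\epsilon)$, the bounds on $\Lambda_j$ follow.

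Let $e$ solve $\cL e=R$ in $\R^d$ with $e(\cdot,-\epsilon)=0$. The time derivatives of $e$ at $t=-\epsilon$ are sums of derivatives of $R$. They are flat on the interface and vanish near $\p\Omega$. So $f^{\rm ap}$ and $u^{\rm ap}-e$ satisfy \eqref{stefan} to infinite order at $t=-\epsilon$, which is compatibility. Finally, \eqref{closing} is Taylor's formula.
\end{proof}

\section{\emph{A priori} estimates}\label{sec-est}

\subsection{Reformulation of the problem on the interface}
Fix compatible data and a history. We look for a smooth admissible continuation of the history $f$ to $[-1,T)$. Given such an $f$, let $w$ solve
\begin{equation}\label{w}
\cL w=0\ \text{ in }\Omega\times(0,T),\qquad\p_\nu w=\p_\nu\cS f_1\ \text{ on }\p\Omega,\qquad w(\cdot,0)=w_0 .
\end{equation}
For $q=0,1,2$, let $S_q\sigma$ be the trace of $\nabla^q\cS\sigma$ from $\Omega^-(t)$, pulled back to $M$. Consider the equation
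\begin{equation}\label{red}
H+\beta V+S_0f_1=w(X,t)+\varphi\qquad\text{on }M\times[0,T),
\end{equation}
where $\varphi\in C^\infty(M\times[0,1])$ is given.

If $\varphi=0$, then $u=w-\cS f_1$ solves \eqref{stefan}, by \eqref{HV} and \eqref{pot}. In that case $f^\sharp$ satisfies \eqref{red} to infinite order at $t=0$, by the proof of Lemma \ref{lem-w0}. The term $\varphi$ will only serve to approximate $\beta=0$ by positive values of $\beta$.

\subsection{\emph{A priori} estimates}
Let $L_j$ be numbers with $\Lambda_j+\|\varphi\|_{C^j}\le L_j$. Fix an integer $k_0>3+d/2$ and put $m=2k_0+1$. The aim of this section is the following result.

\begin{proposition}\label{prop-key}
Assume that $\|f(\cdot,0)\|_{C^2(M)}\le\theta/2$. There are $T_1\in(0,1]$ and $C_1$, depending only on $L_m$, such that every smooth admissible solution of \eqref{red} with $T\le T_1$ satisfies
\begin{equation}\label{key}
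\sup_{0\le t<T}\|f(\cdot,t)\|_{C^2(M)}\le\tfrac34\theta,\qquad\|f\|_{C^3(M_T)}\le C_1 ,
\end{equation}
and
\begin{equation}\label{key2}
\|f\|_{H^k(M_T)}\le C(k,L_m,L_{2k+1})\qquad\text{for every }k\ge2 .
\end{equation}
The constants are independent of $\min g$, and uniform for $\beta\ge0$ in bounded sets.
\end{proposition}

The proof occupies Lemmas \ref{lem-Lp}--\ref{lem-verify}. We take $T\le1$ and work under the \emph{a priori} assumption
\begin{equation}\label{basic}
\|f\|_{C^2(M_T)}\le K:=L_m+1 .
\end{equation}
In these lemmas $0\le t<T$, and constants may depend on $K$ but never on the gap. The cylinders $M_t$ have length between $1$ and $2$, so their Sobolev and interpolation constants are uniform.

\begin{lemma}\label{lem-Lp}
For $1<p<\infty$ and every smooth density $\sigma$,
\[
\|S_0\sigma\|_{L^p(M_t)}+\|S_1\sigma\|_{L^p(M_t)}\le C_p\|\sigma\|_{L^p(M_t)} .
\]
\end{lemma}

\begin{proof}
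The integral over $M$ of the kernel of $S_0$, in either space variable, is at most $C(t-s)^{-1/2}$. Schur's test bounds $S_0$.

For $S_1$, split $\sigma$ by a fixed partition of unity on $M$. Since $\theta$ is small, we can arrange that each piece is carried by one graph, in a fixed compact subset of a cylinder in which the whole interface consists of one or two graphs. By \eqref{basic} these graphs are uniformly Lipschitz in space and time. Extend the carrying graph to a bounded Lipschitz function, and set the density equal to zero after time $t$.

At points of the interface outside the cylinder the kernel is bounded. A point inside the cylinder lies on the carrying graph, or vertically above or below it. In each case the gradient there is dominated by the maximal function of Lemma \ref{lem-max}, evaluated at the horizontal projection of the point. Summing over the pieces proves the lemma.
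\end{proof}

Next we estimate derivatives of the potentials. A \emph{monomial of order $j$} is an expression
\[
c(\alpha,f,\p f)\prod_i\p^{j_i}(\p f),\qquad j_i\ge1,\quad\sum_ij_i=j,
\]
with $c$ smooth; the product is empty if $j=0$. Let $\cF_j$ be the class of finite sums of terms $P\,S(Q)$. Here $S$ is $S_0$ or a component of $S_1$, $P$ and $Q$ are monomials whose orders add up to at most $j$, and $Q$ is a density. For example, $S_0f_1\in\cF_0$.

\begin{lemma}\label{lem-comm}
We have $\p\cF_j\subset\cF_{j+1}$, and for $k\ge2$
\begin{equation}\label{comm}
\p_t^k(S_0f_1)-\p_t(S_0f_k)\in\cF_{k-1}.
\end{equation}
Each expression $F\in\cF_j$ satisfies
\begin{equation}\label{tame}
\|F\|_{L^2(M_t)}\le C\big(1+\|f\|_{H^{j+1}(M_t)}\big).
\end{equation}
\end{lemma}

\begin{proof}
We first reduce $S_2$ to $S_0$ and $S_1$ by the classical integration by parts with the tangential operators $D_{lj}=n_l\p_{y_j}-n_j\p_{y_l}$. For $x\notin\Gamma(t)$ put $\Psi(y,s)=\Phi(x-y,t-s)$. On the interface, with summation over $l$,
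\begin{gather*}
\p_{y_i}\p_{y_j}\Psi=n_in_j\Delta\Psi+n_iD_{lj}\p_{y_l}\Psi+n_lD_{li}\p_{y_j}\Psi,\\
\Delta\Psi=-\p_s\Psi=-\frac{d}{ds}\big[\Psi(X(\alpha,s),s)\big]+X_s\cdot\nabla\Psi .
\end{gather*}
The $D_{lj}$ pull back to vector fields on $M$ whose coefficients are smooth functions of $(\alpha,f,\nabla f)$. Multiply by a density $Q$ and integrate by parts in $\alpha$ and $s$. There is no boundary term at $s=t$, since $x\notin\Gamma(t)$. We obtain
\[
\p_{x_i}\p_{x_j}\cS Q=\cS\big(\p_t(n_in_jQ)\big)+\sum_l\p_{x_l}\cS Q_{ijl}.
\]
If $Q$ is a monomial of order $r$, all densities on the right are sums of monomials of order at most $r+1$. Lemma \ref{lem-sch} allows us to take traces, and so $S_2Q\in\cF_{r+1}$.

Off the interface, $\p_t\cS\sigma=\cS\sigma_t-\dv\cS(X_t\sigma)$. Hence for $q=0,1$, with the evident contractions,
\begin{equation}\label{rules}
\begin{aligned}
\p_\alpha S_q\sigma&=\p_\alpha X\cdot S_{q+1}\sigma,\\
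\p_tS_q\sigma&=S_q\sigma_t+X_t\cdot S_{q+1}\sigma-S_{q+1}(X_t\sigma).
\end{aligned}
\end{equation}
Since $\p X$ has order zero, this proves $\p\cF_j\subset\cF_{j+1}$. As $f_i$ has order $i-1$, \eqref{rules} also gives $\p_tS_0f_i-S_0f_{i+1}\in\cF_{i-1}$. Apply $\p_t^{k-i}$ and sum over $1\le i\le k-1$ to get \eqref{comm}.

To prove \eqref{tame}, we may assume $j\ge1$. By \eqref{basic} and the Gagliardo--Nirenberg inequality, a monomial $P$ of order $i\le j$ satisfies
\[
\|P\|_{L^{2j/i}(M_t)}\le C\big(1+\|f\|_{H^{j+1}(M_t)}\big)^{i/j}.
\]
If $Q$ has order $i\ge1$, the bound for $P\,S(Q)$ follows from H\"older's inequality and Lemma \ref{lem-Lp} with $p=2j/i$. If $Q$ has order zero, then $\p S(Q)\in\cF_1$. Monomials of order at most one are bounded, by \eqref{basic}. So Lemma \ref{lem-Lp} bounds $S(Q)$ in $W^{1,2d}(M_t)\subset L^\infty(M_t)$, and \eqref{tame} follows again.
\end{proof}

The next lemma provides the energy. Differentiating the Dirichlet integral in this way is familiar from the quasistationary problem \cite{Ch,AFJM}. Below, $U_t$ is computed in each phase.

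\begin{lemma}\label{lem-energy}
For a smooth density $\sigma$, the potential $U=\cS\sigma$ satisfies
\[
\frac12\frac{d}{dt}\|\nabla U\|^2_{L^2(\R^d)}+\|U_t\|^2_{L^2(\R^d)}\le\int_M\sigma\,\p_t(S_0\sigma)\,d\alpha+C\int_M\big(\sigma^2+|S_1\sigma|^2\big)\,d\alpha .
\]
\end{lemma}

\begin{proof}
By the transport theorem and Green's formula on both sides of the interface, the left-hand side equals
\[
-\int_{\Gamma(t)}[U_t\,\p_nU]\,dS-\frac12\int_{\Gamma(t)}V\,[|\nabla U|^2]\,dS .
\]
On the interface $U_t^\pm=\p_t(S_0\sigma)-X_t\cdot\nabla U^\pm$ and $[\p_nU]\,dS=-\sigma\,d\alpha$. This produces the first term on the right. The other terms are quadratic in $\nabla U^-=S_1\sigma$ and $\nabla U^+=S_1\sigma-\sigma n/a$, with bounded coefficients.
\end{proof}

The following inequality is where the geometry of the contact is used.

\begin{lemma}\label{lem-coer}
For every $\delta>0$ there is $C_\delta$ with the following property. Let $f$ be an admissible function on $M$, let $\sigma\in H^1(M)$, and suppose that $(X_f)_\#\sigma=G_0-\dv G$ with $G_0,G\in L^2(\R^d)$. Then
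\[
\|\sigma\|_{L^2(M)}^2\le\delta\big(\|\nabla\sigma\|^2_{L^2(M)}+\|G_0\|^2_{L^2(\R^d)}\big)+C_\delta\|G\|^2_{L^2(\R^d)} .
\]
\end{lemma}

\begin{proof}
Otherwise there are sequences $f^i$, $\sigma^i$, $G_0^i$, $G^i$ with $\|\sigma^i\|_{L^2}=1$, with $\nabla\sigma^i$ and $G_0^i$ bounded in $L^2$, and with $G^i\to0$ in $L^2$. Along a subsequence, $f^i\to f$ in $C^1$, $\sigma^i\to\sigma$ in $L^2$, and $G_0^i\rightharpoonup G_0$ in $L^2$. In the limit,
\[
(X_f)_\#\sigma=G_0\,dx .
\]
The left side is carried by a Lebesgue null set, so both sides vanish. The gap of $f$ is non-negative and uniformly convex, so it has at most one zero. Thus $X_f$ is injective once at most two points are removed from $M$. Since $\dim M\ge1$, it follows that $\sigma=0$ almost everywhere. This contradicts $\|\sigma\|_{L^2}=1$.
\end{proof}

\begin{lemma}\label{lem-high}
Under the assumption \eqref{basic}, the estimate \eqref{key2} holds.
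\end{lemma}

\begin{proof}
Fix $k\ge2$ and let constants depend also on $k$ and $L_{2k+1}$. Set
\[
\cE(t)=1+\|f\|_{H^k(M_t)}^2,\qquad U=\cS f_k .
\]
We write $\mathcal R$ for any function with $\|\mathcal R\|^2_{L^2(M\times(0,t))}\le C\cE(t)$.

\emph{Step 1: lower-order terms.} The interface stays in $\Omega'$, so the Neumann data in \eqref{w} are bounded by $CK$. The energy inequality for \eqref{w} bounds $w$ in $L^\infty(0,T;L^2(\Omega))$. Interior estimates up to the initial time then give $\|w\|_{C^k(\Omega'\times[0,T))}\le C$. By the Gagliardo--Nirenberg inequality, every derivative of order at most $k$ of $w(X,t)+\varphi$ is of type $\mathcal R$.

Let $c(\alpha,z,\xi)$ be smooth and let $D$ be a derivative of order between $1$ and $k$. Then
\begin{equation}\label{moser}
D\big[c(\alpha,f,\p f)\big]=c_\xi\cdot D\p f+\mathcal R .
\end{equation}
Indeed, each remaining term is a bounded function times a product of derivatives of $\p^2f$ whose orders add up to at most $k-2$. Since $\p^2f$ is bounded, the Gagliardo--Nirenberg inequality applies.

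\emph{Step 2: time derivatives.} Apply $\p_t^k$ to \eqref{red}. By \eqref{HV}, \eqref{moser} and Lemma \ref{lem-comm},
\[
\p_t(S_0f_k)+\frac\beta a\,\p_tf_k-\dv\big(a_{pp}\nabla f_k+\mathcal R\big)=B\cdot\nabla f_k+\mathcal R,
\]
where $B$ is bounded. Multiply by $f_k$ and integrate over $M\times(0,t)$. The first term is handled by Lemmas \ref{lem-energy} and \ref{lem-Lp}. The second gives $\frac\beta2\int_Mf_k^2/a\ge0$ at time $t$, up to an error $C\cE(t)$.

The initial energy is bounded. Indeed, the trace inequality on each graph and duality give
\[
\|\nabla\Phi(\cdot,\tau)*X_\#\sigma\|_{L^2(\R^d)}\le C\tau^{-3/4}\|\sigma\|_{L^2(M)},\qquad0<\tau\le1,
\]
so that $\|\nabla U(\cdot,0)\|_{L^2}\le C\Lambda_k$. Using $a_{pp}\ge\frac12$ and Young's inequality, we arrive at
\begin{equation}\label{e1}
\|\nabla U(\cdot,t)\|_{L^2(\R^d)}^2+\int_0^t\big(\|U_t\|^2_{L^2(\R^d)}+\|\nabla f_k\|^2_{L^2(M)}\big)\,ds\le C\cE(t).
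\end{equation}

\emph{Step 3: space derivatives.} Apply to \eqref{red} a space-time derivative $D$ of order at most $k-1$. We have $DV=\mathcal R$ and $D(S_0f_1)\in\cF_{k-1}$. Hence \eqref{HV}, \eqref{tame} and \eqref{moser} yield
\[
a_{pp}:\nabla^2Df=\mathcal R .
\]
The coefficients are uniformly Lipschitz and elliptic. The $H^2$ estimate on $M$ at each time gives $\int_0^t\|Df\|^2_{H^2(M)}ds\le C\cE(t)$. By interpolation,
\[
\int_0^t\|Df\|_{H^1(M)}^2\,ds\le C\cE(t)^{1/2}\|f\|_{H^{k-1}(M_t)}\le C\cE(t)^{1-\frac1{2k}} .
\]
This covers every derivative in $\cE$ except $f_k$, and the history contributes a constant. Young's inequality gives
\begin{equation}\label{e2}
\cE(t)\le C+C\int_0^t\|f_k\|_{L^2(M)}^2\,ds .
\end{equation}

\emph{Step 4: conclusion.} By \eqref{pot}, Lemma \ref{lem-coer} applies at each time with $\sigma=f_k$, $G_0=U_t$ and $G=\nabla U$. Together with \eqref{e1} and \eqref{e2}, it gives
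\[
\cE(t)\le C+C\delta\,\cE(t)+C\,C_\delta\int_0^t\cE(s)\,ds .
\]
Choose $\delta$ with $C\delta\le\frac12$ and apply Gronwall's inequality.
\end{proof}

It remains to verify the \emph{a priori} assumption.

\begin{lemma}\label{lem-verify}
There is $T_1>0$, depending only on $L_m$, such that \eqref{basic} and \eqref{key} hold whenever $T\le T_1$.
\end{lemma}

\begin{proof}
We have $\|f\|_{C^2(M_0)}\le K-1$. As long as $\|f\|_{C^2(M_t)}\le K$, Lemma \ref{lem-high} with $k=k_0$ and the Sobolev embedding give $\|f\|_{C^3(M_t)}\le C_1$. Integrating in time,
\[
\|f\|_{C^2(M_t)}\le K-1+CC_1t,\qquad\|f(\cdot,t)\|_{C^2(M)}\le\tfrac12\theta+CC_1t .
\]
Take $T_1\le1$ with $CC_1T_1\le\min\{\frac12,\frac\theta4\}$. The claim follows by continuity, and Proposition \ref{prop-key} is proved.
\end{proof}

\section{Proof of the main theorems}\label{sec-proof}

We need one more ingredient, the local solvability of \eqref{red} for $\beta>0$. The fixed-point argument follows the approach of Chen and Reitich \cite{CR}. The existence time it gives may depend on the gap and on $\beta$.

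\begin{lemma}\label{lem-local}
Let $\beta>0$ and $0\le t_1<1$. Let $f$ be smooth and admissible on $[-1,t_1]$, with $\|f(\cdot,t_1)\|_{C^2(M)}<\theta$. Suppose that $f$ solves \eqref{red} on $[0,t_1]$; if $t_1=0$, this means to infinite order at $t=0$. Then $f$ continues beyond $t_1$ as a smooth admissible solution.
\end{lemma}

\begin{proof}
Let $\bar f$ be a smooth extension of $f$. It solves \eqref{red} to infinite order at $t_1$. For small $\tau$, consider the closed convex set of functions $\tilde f$ on $M\times[-1,t_1+\tau]$ which equal $f$ for $t\le t_1$ and satisfy $\|\tilde f-\bar f\|_{C^{3+\gamma}}\le1$. These functions are admissible and have a common tubular neighborhood width.

Let $F[\tilde f]$ be the function $w(X,t)+\varphi-S_0f_1$ computed from $\tilde f$. By Lemma \ref{lem-sch} and interior estimates for $w$, it is bounded in $C^{2+\gamma}$ on $[t_1,t_1+\tau]$ and depends continuously on $\tilde f$. Solve the quasilinear parabolic equation
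\[
\beta\hat f_t/a(\alpha,\hat f,\nabla\hat f)+H[\hat f]=F[\tilde f],\qquad\hat f(\cdot,t_1)=f(\cdot,t_1),
\]
on the closed manifold $M$. For small $\tau$ the solution exists on $[t_1,t_1+\tau]$ and is bounded in $C^{4+\gamma}$, uniformly in $\tilde f$ and $\tau$. The difference $\hat f-\bar f$ and its time derivative vanish at $t_1$. Hence its $C^{3+\gamma}$ norm tends to zero with $\tau$. For small $\tau$ the map $\tilde f\mapsto\hat f$ is therefore a continuous compact self-map, and Schauder's theorem gives a fixed point $f$.

Suppose that $f\in C^{j+\gamma}$ on $[-1,t_1+\tau]$ for some $j\ge3$. Then $F[f]\in C^{j-1+\gamma}$ on $[t_1,t_1+\tau]$, and its derivatives at $t_1$ in this class are those of $F[\bar f]$. Thus $f\in C^{j+1+\gamma}$ for $t\ge t_1$, and the equation shows that its derivatives at $t_1$ are those of $\bar f$. So $f\in C^{j+1+\gamma}$ on the whole interval. By induction $f$ is smooth.
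\end{proof}

\subsection{Proof of Theorem \ref{main}}
Take the data and the history of Proposition \ref{prop-data}. Put $L_j=\Lambda_j^*+2$, and let $T_1$ and $C_1$ be given by Proposition \ref{prop-key}. They do not depend on $\epsilon$, so we may assume $2\epsilon<T_1$.

\emph{Step 1: the gap closes.} Consider a smooth admissible solution of \eqref{red} on $[0,T)$, with $T\le2\epsilon$ and $\|\varphi\|_{C^m}\le1$. By \eqref{key}, the second space-time derivatives of $g$ are bounded independently of $\epsilon$. So \eqref{closing} gives
\[
g(0,t)=\lambda(\epsilon-t)+O(\epsilon^2),\qquad\nabla g(0,t)=O(\epsilon).
\]
Since $\nabla^2g\ge c_0$, the minimum $\ell(t)$ of $g(\cdot,t)$ is attained at a unique point $x'(t)=O(\epsilon)$. Hence
\begin{equation}\label{ell}
\ell(t)=\lambda(\epsilon-t)+O(\epsilon^2),\qquad\ell'(t)=g_t(x'(t),t)=-\lambda+O(\epsilon).
\end{equation}
Admissibility requires $\ell>0$. For small $\epsilon$ this forces $T\le\epsilon+O(\epsilon^2)<2\epsilon$.

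\emph{Step 2: existence up to contact for $\beta>0$.} Take $\varphi=0$. Lemma \ref{lem-local} yields a solution, which we continue to a maximal interval $[0,T)$. By Step 1, $T<2\epsilon$. By Proposition \ref{prop-key}, $f$ extends smoothly to $t=T$ with $\|f(\cdot,T)\|_{C^2(M)}<\theta$. If $\ell(T)>0$, Lemma \ref{lem-local} would continue it further. Thus $\ell(T)=0$, and \eqref{ell} gives
\begin{equation}\label{rate}
T=\epsilon+O(\epsilon^2),\qquad\tfrac12\lambda(T-t)\le\ell(t)\le2\lambda(T-t).
\end{equation}

\emph{Step 3: existence up to contact for $\beta=0$.} Fix $\epsilon$. Choose $\varphi_0\in C^\infty(M\times[0,1])$ whose Taylor series at $t=0$ is that of the normal velocity of the history. For small $\beta'>0$, consider \eqref{red} with $\beta'$ in place of $\beta$ and with $\varphi=\beta'\varphi_0$. The history solves this equation to infinite order at $t=0$. So Step 2 applies, and gives solutions $f^{\beta'}$ with contact times $T_{\beta'}$ satisfying \eqref{rate}.

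For each $j$ we have $\|\varphi\|_{C^j}\le1$ once $\beta'$ is small. Thus \eqref{key2} holds uniformly as $\beta'\to0$. Along a subsequence, $T_{\beta'}\to T$ and $f^{\beta'}\to f$ in $C^\infty$ on compact subsets of $M\times[-1,T)$. The limit satisfies \eqref{key}, \eqref{key2} and \eqref{rate}. In particular it is admissible for $t<T$ and smooth up to $t=T$. By the continuity in Lemma \ref{lem-sch}, it solves \eqref{red} with $\beta=0$ and $\varphi=0$.

\emph{Step 4: the singularity is a simple splash.} In both cases $u=w-\cS f_1$ solves \eqref{stefan} on $[0,T)$. Split $f_1$ by a partition of unity into pieces carried by single graphs. These graphs and densities are smooth up to $t=T$. Lemma \ref{lem-sch}, applied to each piece separately, bounds all derivatives of $\cS f_1$ off the interface. All derivatives of $w$ are bounded on compact subsets of $\Omega$. Near $\p\Omega$, the function $u$ solves the Neumann heat problem with compatible data. Hence all derivatives of $u^\pm$ are bounded.

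At time $T$ the gap is uniformly convex and has exactly one zero. So the terminal surface is a simple contact surface. At the contact point $g_t=\ell'(T)<0$, which means that the sum of the two normal velocities is positive. This proves (1). By \eqref{key2}, $f(\cdot,T)=f^{\rm ap}(\cdot,-\epsilon)+O(\epsilon)=O(\epsilon)$ in every $C^k(M)$. This proves (2).

\emph{Step 5: stability.} The proof of (1) used only that the data have a history with
\begin{equation}\label{open}
\Lambda_m<\Lambda_m^*+1,\qquad\|f(\cdot,0)\|_{C^2(M)}<\theta/2,\qquad\text{and \eqref{closing}}.
\end{equation}
The higher $\Lambda_j$ only had to be finite. Fix $\epsilon$ and consider compatible data close to $(\Gamma_0^\epsilon,u_0^\epsilon)$. Any prescribed finite number of the Taylor coefficients of $f^\sharp$ then change by a small amount. In Borel's construction, the remaining coefficients can be realized by a correction that is arbitrarily small in a prescribed $C^j$ norm. So there is a function with the new Taylor series, stationary for $t\le-\frac12$, and as close to the old history in $C^{m+2}(M_0)$ as we wish.

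The old history is a compact family of embeddings, so the new function is admissible and is a history. By Lemma \ref{lem-sch}, the new $w_0$ is close to the old one in $C^m$ in each phase, after pulling back. By Lemma \ref{lem-w0} it is smooth across the interface. Therefore \eqref{open} persists, and (3) follows.

\emph{Step 6: necessity of \eqref{balanced}.} Let $\beta=0$ and consider any simple splash. Use the coordinates \eqref{sheets} of its terminal surface. For $t<T$ close to $T$, \eqref{GT} gives
\[
H_+-H_-=g\int_0^1\p_{x_d}u^+(x',-h_-+sg,t)\,ds .
\]
All derivatives of the integral in $(x',t)$ are bounded. Hence it converges in $C^\infty$ as $t\to T$, and its limit is the required $\kappa$. \qed

\begin{remark}
The breakdown does not rest on a uniqueness theorem. Any smooth solution of \eqref{stefan} with the above data joins smoothly to the history, and $u+\cS f_1$ then solves \eqref{w}. So Proposition \ref{prop-key} and Step 1 apply to it, and it cannot remain embedded beyond time $\epsilon+O(\epsilon^2)$.
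\end{remark}

\subsection{Proof of Theorem \ref{shapes}}
We begin with necessity in (2). In any splash, $u$ is continuous and has bounded gradient off the interface. So it is uniformly Lipschitz near a contact point. Since $u=H$ on the interface when $\beta=0$, the mean curvatures agree at every contact pair of the terminal surface.

Now let terminal surfaces $X^i$ converge to $X$ in $C^2$, and choose contact pairs $\alpha^i_\pm$. The $X^i$ are injective on all balls in $M$ of some fixed radius. A subsequence of the pairs therefore converges to two distinct points. These form a contact pair of $X$ with equal mean curvatures.

For sufficiency, choose a contact pair $\alpha_\pm$ of $X$, with equal mean curvatures if $\beta=0$. The open collar of Definition \ref{def-contact} does not meet $X(M)$. Otherwise it would also contain collar points with $s$ close to $0$ a second time, contrary to injectivity. Let $\psi\ge0$ be smooth on $M$, vanishing only at $\alpha_\pm$ and equal to $|x'|^2$ near these points. For small $\delta>0$, the surface $X-\delta\psi N$ then has only the contact pair $\alpha_\pm$. Its sheets are $h_\pm+\delta|x'|^2+O(|x'|^3)$, so it is a simple contact surface. It tends to $X$ in $C^\infty$ as $\delta\to0$. If $\beta>0$, Theorem \ref{main} applies to it, and (1) follows.

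Let $\beta=0$. The last perturbation changes both mean curvatures at the contact by the same amount. So we may assume that $X$ is simple, with $H_+(0)=H_-(0)=:H_0$. Let $Q_\pm$ be the quadratic Taylor polynomials of $h_\pm$ at $0$. By the Cauchy--Kovalevskaya theorem, there are local solutions of $\cM(\tilde h_\pm)=H_0$ with the same Cauchy data on $\{x_1=0\}$ as $Q_\pm$. Since $\Delta Q_\pm=H_0$, we have $\tilde h_\pm-h_\pm=O(|x'|^3)$.

Let $\chi$ be a cut-off function equal to $1$ near $0$, and replace $h_\pm$ by
\[
h_\pm+\chi(x'/r)\,(\tilde h_\pm-h_\pm).
\]
This changes the surface by $O(r)$ in $C^2$. For small $r$ the gap stays uniformly convex near $0$, with minimum value zero at $0$. The new surface is thus simple, and it is balanced with $\kappa=0$. Theorem \ref{main} applies to it. Letting $r\to0$ completes the proof. \qed

\end{document}
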